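\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Gb}{\overline{\Gamma}}

\begin{document}

\title{Abelian subgroups and centralizers in Cremona groups of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
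\maketitle

\begin{abstract}
Let $X$ be a variety of dimension $n$ over an algebraically closed field of any characteristic. We prove that every finitely generated abelian subgroup of $\Bir(X)$ has a subgroup of corank at most $121n^3$ which acts by translations on the generic fiber of a fibration. If $f\in\Bir(X)$ fixes no non-constant rational function, then the abelian subgroups of its centralizer have rank at most $122n^3$ modulo elliptic elements. Both results come from a sharp inequality between rank and degree growth. In the plane, this inequality gives Zhao's theorem on copies of $\ZZ^2$ in the Jonqui\`eres group.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $X$ is an irreducible projective variety of dimension $n\geq1$ over an algebraically closed field $\KK$, and $L=\KK(X)$ is its function field. The characteristic is arbitrary. For $X=\PP^n$, the group $\Bir(X)$ is the Cremona group $\operatorname{Cr}_n(\KK)$. We fix a very ample divisor $H$ and put $\deg(f)=f^*H\cdot H^{n-1}$ for $f\in\Bir(X)$. Intersection numbers are computed on a birational model on which all the maps involved are morphisms.

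A subgroup of $\Bir(X)$ is \emph{bounded} if $\deg$ is bounded on it, and an element is \emph{elliptic} if it generates a bounded group. A \emph{first integral} of a subgroup is a non-constant invariant rational function. The \emph{corank} of a subgroup $A'$ of an abelian group $A$ is the dimension of $(A/A')\otimes\QQ$.

\paragraph{Translation groups.}
Let $\Lambda\subset\Bir(X)$ be a subgroup and let $F=L^\Lambda$ be its field of invariants. We call $\Lambda$ a \emph{translation group} if $L\otimes_F\Fb$ is the function field of a connected commutative algebraic group over $\Fb$ on which $\Lambda$ acts by translations. Thus $\Lambda$ preserves each fiber of a rational fibration, whose base may be a point, and acts on the geometric generic fiber by translations.

Mordell--Weil groups of elliptic surfaces and groups of maps $(x,y)\mapsto(x,R(x)y)$ are examples, up to finite index. The second example shows that abelian groups with no non-trivial elliptic element can have any rank, already in the plane.

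\paragraph{Three exponents.}
Let $\Lambda\subset\Bir(X)$ be isomorphic to $\ZZ^r$. We write it additively, inside Euclidean space $\RR^r$, and we put $H_u=u^*H$. The logarithm of the first dynamical degree,
\[
\theta(u)=\lim_{k\to\infty}\tfrac1k\log\deg(ku),
\]
extends to a convex, positively homogeneous function on $\RR^r$. Let $W$ be the kernel of the seminorm $\|u\|=\max(\theta(u),\theta(-u))$. Let $\Sigma_N$ be the set of $u\in\ZZ^r$ with $|u|\leq N$ which lie within distance $\sqrt r$ of $W$. We define $\ell=r-\dim W$ and
\[
a=\limsup_{N\to\infty}\ \max_{u\in\Sigma_N}\frac{\log\deg(u)}{\log N},\qquad
v=\limsup_{N\to\infty}\ \max_{u_i\in\Sigma_N}\frac{\log(H_{u_1}\cdots H_{u_n})}{\log N}.
\]
So $\ell$ counts the directions of exponential growth, while $a$ and $v$ measure the growth of degrees and of volumes in the remaining directions.

\paragraph{Main results.}

\begin{thm}\label{abelianthm}
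Every finitely generated abelian subgroup of $\Bir(X)$ contains a translation group of corank at most $121n^3$.
\end{thm}

\begin{thm}\label{centthm}
Let $\Gamma\subset\Bir(X)$ be a subgroup with no first integral, for instance a cyclic one. In every abelian subgroup of the centralizer of $\Gamma$, the elliptic elements form a subgroup of corank at most $122n^3$.
\end{thm}

\begin{cor}\label{geomcor}
Suppose that $\Bir(X)$ contains a group $\Lambda\simeq\ZZ^r$ with $r>121n^3$.
\begin{enumerate}
\item Some non-trivial element of $\Lambda$ has first dynamical degree $1$.
\item If $X$ is not uniruled, then it has a rational fibration, possibly over a point, whose geometric generic fiber is birational to a non-zero abelian variety.
\end{enumerate}
\end{cor}

These results are deduced from the next two theorems. The first one is the central statement of the paper.

\begin{thm}\label{mainthm}
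Let $\Lambda\simeq\ZZ^r$ be an unbounded subgroup of $\Bir(X)$. Then there are an integer $\kappa\geq1$ and a subgroup $\Lambda'\subset\Lambda$, with $\kappa$ algebraically independent first integrals, such that
\[
\operatorname{corank}\Lambda'\ \leq\ \ell+\min(v,\kappa a).
\]
\end{thm}

\begin{thm}\label{growththm}
For every subgroup $\Lambda\simeq\ZZ^r$ of $\Bir(X)$ we have $\ell\leq n-1$, $a\leq120n^2$ and $v\leq(n-1)a$.
\end{thm}

\begin{rmk}
The inequality of Theorem \ref{mainthm} is sharp (Example \ref{sharp}). We have not determined the optimal bounds in Theorems \ref{abelianthm} and \ref{centthm}. The examples of Section \ref{proofsection} show that the first is at least $n-1$, and that the second is at least of order $n^2/16$.
\end{rmk}

\paragraph{Previously known results.}
Centralizers in $\operatorname{Cr}_2(\KK)$ were studied, for the various types of elements of infinite order, in \cite{Giz80,Can11,CD12,BD15,BC16}. S. Zhao \cite{Zha19} settled the last case and classified the embeddings of $\ZZ^2$. His Theorem 1.1 lists four situations. Up to finite index, the first three are translation groups and the fourth contains a translation group of corank one. Theorem \ref{abelianthm} extends this structure to all ranks, all dimensions and all varieties. It does not provide normal forms, as \cite{Zha19} does in the plane.

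The new step in Zhao's classification is his Corollary 1.4: a copy of $\ZZ^2$ in the Jonqui\`eres group which acts faithfully on the base is bounded. It follows from the case $\ell=0$, $v\leq1$ of Theorem \ref{mainthm}, see Example \ref{plane}. Theorem \ref{centthm} extends the bound on ranks contained in \cite[Theorem 3.2]{Zha19}. We do not extend the finite generation statement of that theorem.

H. Nie and S. Zhao \cite{NZ26} have recently treated non-invertible commuting skew products of the plane. In higher dimension, A. Lonjou and C. Urech \cite[Theorem 1.6]{LU21} restrict the centralizers of maps which are not pseudo-regularizable. For automorphisms of compact K\"ahler manifolds, T.-C. Dinh and N. Sibony \cite{DS04} proved that a free abelian group whose non-trivial elements have positive entropy has rank at most $n-1$. The inequality $\ell\leq n-1$ and the first part of Corollary \ref{geomcor} are birational analogues of their theorem. We know of no earlier bound, depending only on the dimension, for arbitrary abelian groups of birational maps.

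\paragraph{Comparison with other results.}
The arguments of \cite{Zha19} start from an invariant pencil and follow the indeterminacy points in its fibers. No such pencil is known in our setting, and we argue differently.

Theorem \ref{growththm} is derived from Siu's inequality. Its use for degree growth goes back to \cite{Dan20,CX20}, and our Lemma \ref{onestep} is close in spirit to the recursive inequalities of J. Xie \cite{Xie24}. For recent work on the degrees of a single map see \cite{Hu26}. We claim no novelty for the case $r=1$ of Theorem \ref{growththm}; what we need is that the exponent does not depend on $r$.

The proof of Theorem \ref{mainthm} borrows two tools from Diophantine geometry: interpolation determinants, as in \cite{BP89}, and the scheme of proof of the zero estimates of \cite{MW81,Phi86}. Commutativity enters through the fact that the graph of each $u\in\Lambda$ is invariant under the diagonal action of $\Lambda$ on $X\times X$.

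\section{Degrees in an abelian group}\label{degrees}

In this section $\Lambda\simeq\ZZ^r$ is a subgroup of $\Bir(X)$, with $r\geq1$.

\subsection{Siu's inequality}

Let $\cC$ be the set of non-zero finite sums $\sum c_uH_u$ with real coefficients $c_u\geq0$. They are nef and big on a suitable model. For $A,B\in\cC$ we write $A\leq B$ if
\[
A\cdot C_2\cdots C_n\leq B\cdot C_2\cdots C_n\quad\text{for all }C_2,\dots,C_n\in\cC .
\]
The action of $\Lambda$ on $\cC$ preserves intersection numbers, hence also this relation.

Siu's inequality states that, if $A,B$ are nef and $tB^n>nA\cdot B^{n-1}$, then $tB-A$ is big (\cite[Theorem 2.2.15]{Laz04}, and \cite{Cut15} for arbitrary fields). Therefore
\begin{equation}\label{siu}
A\leq n\,\frac{A\cdot B^{n-1}}{B^n}\,B\qquad(A,B\in\cC).
\end{equation}
In particular $H_u\leq n\deg(u)H$, and so $\deg(u+w)\leq n\deg(u)\deg(w)$. It follows in the usual way that $\theta$ is well defined, non-negative and subadditive, and that $\log\deg(u)=\theta(u)+o(|u|)$. It also follows that the elliptic elements of an abelian group form a subgroup.

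\begin{lem}\label{small}
If $A_1,\dots,A_m\in\cC$ have sum $A$, then $A_j\leq\frac nmA$ for some $j$.
\end{lem}
\begin{proof}
Choose $j$ with $A_j\cdot A^{n-1}\leq A^n/m$ and apply \eqref{siu}.
\end{proof}

\subsection{Directions of exponential growth}

\begin{prop}\label{lyapunov}
The function $\theta$ is the maximum of at most $n$ linear forms, and $\ell\leq n-1$.
\end{prop}
\begin{proof}
Being convex and homogeneous, $\theta$ is the supremum of its differentials at the points where it is differentiable. Suppose that it has $n+1$ distinct gradients $\chi_0,\dots,\chi_n\in\RR^r$, at points $w_0,\dots,w_n$. For $\varepsilon>0$ put $t_i=-\varepsilon|\chi_i|^2/2$. Then
\[
t_i-t_j+\theta\big(w_j+\varepsilon(\chi_i-\chi_j)\big)=\theta(w_j)-\tfrac\varepsilon2|\chi_i-\chi_j|^2+o(\varepsilon).
\]
Fix $\varepsilon$ so small that the left side is less than $\theta(w_j)$ whenever $i\neq j$.

Write $[w]$ for a lattice point nearest to $w$, and put $A_i=e^{kt_i}H_{[k\varepsilon\chi_i]}$. By Lemma \ref{small}, there is an index $j$ such that $A_j\leq n\sum_{i\neq j}A_i$ for infinitely many positive integers $k$. Pull this inequality back by $[kw_j]-[k\varepsilon\chi_j]$ and intersect with $H^{n-1}$. Taking logarithms, dividing by $k$ and passing to the limit, we get
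\[
\theta(w_j)\leq\max_{i\neq j}\Big(t_i-t_j+\theta\big(w_j+\varepsilon(\chi_i-\chi_j)\big)\Big).
\]
This contradicts the choice of $\varepsilon$.

So $\theta$ is the maximum of at most $n$ linear forms, and $W$ is their common kernel. They are linearly dependent, because $\theta\geq0$. Hence $\ell\leq n-1$.
\end{proof}

\subsection{Iterates of one element}

For $A,B\in\cC$ and $u\in\Lambda$ put
\[
d(A,B)=\inf\{t\geq0\mid e^{-t}B\leq A\leq e^tB\},\qquad\delta(B,u)=d(B,u^*B).
\]
Then $d$ is a $\Lambda$-invariant pseudo-distance, finite by \eqref{siu}. The function $\delta(B,\cdot)$ is even and subadditive, and $\delta(A,u)\leq\delta(B,u)+2d(A,B)$.

An \emph{average of $B$ over} a finite set $S\subset\Lambda$ is a convex combination $B'$ of the $w^*B$, $w\in S$. Since $\Lambda$ is abelian, an average satisfies
\begin{equation}\label{average}
\delta(B',u)\leq\delta(B,u)\ \text{ for all }u\in\Lambda,\qquad d(B,B')\leq\max_{w\in S}\delta(B,w).
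\end{equation}

\begin{lem}\label{onestep}
Let $B\in\cC$ and let $w\in\Lambda$ satisfy $\|w\|\leq1$. There is an average $B'$ of $B$ over $\{iw\mid |i|<2n\}$ such that $\delta(B',w)\leq5n$.
\end{lem}
\begin{proof}
Put $m=2n-1$, $B_i=(iw)^*B$ and $A_i=e^{-i^2-2i}B_i$. By Lemma \ref{small}, applied to $A_0,\dots,A_m$, one of these classes, say $A_j$, is at most the sum of the others.

Fix $C_2,\dots,C_n\in\cC$. Put $x_k=B_k\cdot C_2\cdots C_n>0$ and $y_k=e^{-(2j+2)k}x_k$. Pulling our inequality back by $(k-j)w$ gives
\[
y_k\leq\sum_{\substack{-j\leq l\leq m-j\\ l\neq0}}e^{-l^2}y_{k+l}\qquad(k\in\ZZ).
\]
The sequence $(y_k)_{k\geq0}$ is bounded, since $x_k=O(\deg(kw))$ and $\theta(w)\leq1$. As $\sum_{l\neq0}e^{-l^2}<4/5$, we obtain $\sup_{k\geq j}y_k\leq\frac45\sup_{k\geq0}y_k$. So the second supremum is attained at an index $i<j$. From $y_m\leq y_i$ we get $x_m\leq\rho^{m-i}x_i$, where $\rho=e^{4n}$.

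Since $C_2,\dots,C_n$ are arbitrary, the class $B^+=\sum_{0\leq i<m}\rho^{-i}B_i$ satisfies $\rho^{-m}B_m\leq B^+$. Hence
\[
w^*B^+\leq\rho\,(B^++\rho^{-m}B_m)\leq2\rho B^+\leq e^{5n}B^+ .
\]
Now repeat the construction with $B^+$ and $-w$. The new class still satisfies this inequality for $w$, and it also satisfies it for $-w$. It remains to normalize its coefficients.
\end{proof}

\begin{lem}\label{doubling}
If $\|2^kw\|\leq1$, then $\delta(B,2^kw)\leq4n\,\delta(B,w)+40n^2k+5n$ for all $B\in\cC$.
\end{lem}
\begin{proof}
Apply Lemma \ref{onestep} successively to $w,2w,\dots,2^kw$. This gives classes $B^{(0)},\dots,B^{(k)}$ with $\delta(B^{(i)},2^iw)\leq5n$. By \eqref{average} we have $d(B,B^{(0)})\leq2n\,\delta(B,w)$ and
\[
d(B^{(i)},B^{(i+1)})\leq2n\,\delta(B^{(i)},2^{i+1}w)\leq20n^2 .
\]
Finally $\delta(B,2^kw)\leq5n+2d(B,B^{(k)})$.
\end{proof}

\subsection{Directions of polynomial growth}

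Applying Lemma \ref{doubling} to one generator at a time would give an exponent depending on $r$. To avoid this we choose, at each scale, one class which is almost invariant in all directions of $W$. For $T\geq1$ let
\[
O_T=\{u\in\RR^r\mid |u|\leq T,\ \|u\|\leq1/2\},\qquad S_T=O_T\cap\ZZ^r,\qquad c_1=5^{r+1}n .
\]

\begin{lem}\label{box}
Every $B\in\cC$ has an average $B'$ over $c_1O_T\cap\ZZ^r$ such that $\delta(B',u)\leq c_1$ for all $u\in S_T$.
\end{lem}
\begin{proof}
Take a maximal family $w_1,\dots,w_q$ in $2O_T\cap\ZZ^r$ with $w_i-w_j\notin O_T$ for $i\neq j$. The sets $w_i+\frac12O_T$ are disjoint and contained in $\frac52O_T$, so $q\leq5^r$. By maximality, the sets $w_i+S_T$ cover $S_T+S_T$.

Apply Lemma \ref{onestep} successively to $w_1,\dots,w_q$, and let $B'$ be the average of the result over $S_T$ with equal coefficients. By \eqref{average}, $\delta(B',w_i)\leq5n$ for all $i$. For $u\in S_T$, the covering gives
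\[
u^*B'\leq\sum_iw_i^*B'\leq5^re^{5n}B'.
\]
Since $S_T=-S_T$, the lemma follows.
\end{proof}

\begin{prop}\label{polynomial}
We have $\deg(u)=O(N^{120n^2})$ for $u\in\Sigma_N$.
\end{prop}
\begin{proof}
We use the following fact: for each $\varepsilon>0$ there is $R_\varepsilon$ such that every point of $W$ lies within distance $R_\varepsilon$ of a lattice point $w$ with $\|w\|\leq\varepsilon$. Indeed, the image of $W$ in the compact torus $\RR^r/\ZZ^r$ is covered by finitely many small balls centered at images of points of $W$. So every point of $W$ becomes close to a lattice point after subtracting one of these finitely many centers. Note also that the distance from $u$ to $W$ is $O(\|u\|)$.

Let $T=2^k$, with $k$ to be chosen. Starting from $B_0=H$, use Lemma \ref{box} to define $B_{j+1}$ as an average of $B_j$ over $c_1O_{T^{j+1}}\cap\ZZ^r$, with $\delta(B_{j+1},\cdot)\leq c_1$ on $S_{T^{j+1}}$. We estimate $d(B_j,B_{j+1})$. The constants $c_2,c_3$ below do not depend on $k$ or $j$.

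Let $T'$ be the least power of $2$ with $T'\geq4c_1T$. Let $u\in c_1O_{T^{j+1}}\cap\ZZ^r$, with orthogonal projection $u_W$ on $W$. Choose $w\in\ZZ^r$ within distance $R_{1/T'}$ of $u_W/T'$, with $\|T'w\|\leq1$. Then $\|u-T'w\|\leq c_1$. By the fact above with $\varepsilon=1/2$, we can write
\[
u=T'w+w'+w'',\qquad w',w''\in\ZZ^r,\quad\|w'\|\leq1/2,\quad|w''|\leq c_2 .
\]
Here $|w|\leq T^j/4+R_{1/T'}$, and $|w'|$ is bounded independently of $j$. So $w$ and $w'$ belong to $S_{T^j}$ once $j$ is large. Moreover $\delta(B_j,w'')\leq\delta(H,w'')$ by \eqref{average}. Lemma \ref{doubling}, applied to $T'w$, now gives
\[
\delta(B_j,u)\leq40n^2k+c_3 .
\]
As $60\log2>40$, we can fix $k$ so that the right side is at most $60n^2\log T$. Then $d(B_j,B_{j+1})\leq60n^2\log T$ for large $j$, and hence
\[
d(H,B_j)\leq60n^2\log T^j+O(1).
\]
Given $N$, choose $j\geq1$ such that $T^j$ is comparable to $N$ and $\Sigma_N$ is within bounded distance of $S_{T^j}$. For $u\in\Sigma_N$ we get
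\[
\delta(H,u)\leq2d(H,B_j)+O(1)\leq120n^2\log N+O(1).
\]
Since $\deg(u)\leq e^{\delta(H,u)}H^n$, the proposition follows.
\end{proof}

\section{Construction of first integrals}\label{integrals}

This section contains the proof of Theorem \ref{mainthm}. We keep the group $\Lambda\simeq\ZZ^r$. Let $\Omega$ be an algebraic closure of $\KK(X\times X)$, and let $(x,y)\in X(\Omega)^2$ be the tautological generic point.

\subsection{Generic orbits}

The two lemmas of this subsection are essentially known. Compare \cite{BGR17} for the first and \cite{BMS24} for the second.

\begin{lem}\label{artin}
Let $\Gamma$ act birationally on a variety $Y$, and let $\eta\in Y(\Omega)$ be generic over $\KK$. If $\varphi_1,\dots,\varphi_s\in\KK(Y)$ are linearly independent over $\KK(Y)^\Gamma$, then the functions $\gamma\mapsto\varphi_i(\gamma\eta)$ are linearly independent over $\Omega$. In particular, if the closure of $\Gamma\eta$ in $Y_\Omega$ has codimension $\kappa$, then $\Gamma$ has $\kappa$ algebraically independent first integrals.
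\end{lem}
\begin{proof}
Suppose that $\sum c_i\gamma^*\varphi_i=0$ for all $\gamma$, with $c_i\in\KK(Y)$ not all zero. Take such a relation of minimal length, with one coefficient equal to $1$. Applying an element of $\Gamma$ and subtracting shows that all the $c_i$ are invariant, a contradiction. So the matrix $(\gamma^*\varphi_i)$ has rank $s$. It keeps this rank under the embedding $\KK(Y)\to\Omega$ given by $\eta$. For the last assertion, apply this to the monomials in a transcendence basis of $\KK(Y)$ over $\KK(Y)^\Gamma$.
\end{proof}

\begin{lem}\label{bounded}
Suppose that $\Lambda$ has no first integral on $X$, and that the closure of the diagonal orbit $\Lambda(x,y)$ has dimension at most $n$. Then $\Lambda$ is bounded.
\end{lem}
\begin{proof}
By Lemma \ref{artin}, the diagonal action has $n$ algebraically independent first integrals. By the same lemma applied to $X$, its field of invariants is linearly disjoint over $\KK$ from the function field of the first factor. We thus have an invariant map $P=[P_0:\dots:P_n]:X\times X\dashrightarrow\PP^n$, given by bihomogeneous forms, such that $P_b=P(b,\cdot)$ is generically finite for general $b\in X(\KK)$.

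Let $u\in\Lambda$. For general $b$ and $b'=u(b)$ we have $P_{b'}\circ u=P_b$. So the graph of $u$ is an irreducible component of the set of pairs $(\xi,\xi')$ such that
\[
P_i(b,\xi)P_j(b',\xi')=P_j(b,\xi)P_i(b',\xi')\qquad\text{for all }i,j.
\]
The degrees of these equations do not depend on $u$. B\'ezout's theorem bounds the degree of the graph, hence $\deg(u)$.
\end{proof}

\subsection{A zero estimate}

Let $R=L\otimes_\KK\Omega$. The points of $\Spec R$ are the irreducible subvarieties $Y\subset X_\Omega$ which lie in no proper closed subset defined over $\KK$. We call these subvarieties \emph{admissible}. The group $\Lambda$ permutes them, preserving dimensions and inclusions. The points of $\Lambda x$ are admissible. We write $\mathfrak m_Y$ for the maximal ideal of the local ring of $R$ at $Y$.

Embed $X$ in $\PP^M$ by $H$, with affine coordinates $z_1,\dots,z_M\in L$. Let $E_u\subset L$ be the $\KK$-span of $1,u^*z_1,\dots,u^*z_M$. A product of subspaces of $L$ means the span of the products of their elements.

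From now on $N$ is a large integer and $\Sigma=\Sigma_N$. Implied constants do not depend on $N$. We denote by $j\Sigma$ the sum of $j$ copies of $\Sigma$. Note that $\Sigma$ contains $0$, the standard basis vectors and their opposites. Put
\[
m_0=n+(n+2)^M .
\]
An element of $R$ has \emph{weight at most $t$} if it lies in $(E_{u_1}\cdots E_{u_t})\otimes\Omega$ for some $u_1,\dots,u_t\in m_0\Sigma$.

Every $u\in2m_0\Sigma$ is within bounded distance of some $u'\in\Sigma_{3m_0N}$, and then $H_u\leq O(1)H_{u'}$. Therefore
\begin{equation}\label{sizes}
\deg(u)\leq N^{a+o(1)},\qquad H_{u_1}\cdots H_{u_n}\leq N^{v+o(1)}\qquad(u,u_i\in2m_0\Sigma).
\end{equation}
Both $a$ and $v$ are finite, by Proposition \ref{polynomial} and \eqref{siu}.

\begin{prop}\label{zero}
Fix a constant $c$, and let $N$ be large enough in terms of $c$. Suppose that there are an integer $\mu\geq1$ and ideals $I_0,\dots,I_n$ of $R$, generated by elements of weight at most $t\leq c\mu\log N$, such that:
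\begin{enumerate}
\item $I_0\neq0$;
\item $I_j\subset\mathfrak m_Y^\mu$ whenever $I_{j+1}$ vanishes on an admissible $Y$;
\item $I_n$ vanishes at $ux$ for all $u\in n\Sigma$.
\end{enumerate}
Then the conclusion of Theorem \ref{mainthm} holds.
\end{prop}
\begin{proof}
\emph{First step: choice of a subvariety.}
Let $Z_j\subset\Spec R$ be the common zero locus of the ideals $w^*I_j$, $w\in j\Sigma$. By the second condition, $uZ_{j+1}\subset Z_j$ for all $u\in\Sigma$, and in particular $Z_{j+1}\subset Z_j$. By the third condition, $x\in Z_n$.

Let $d_j$ be the largest dimension of a member of $Z_j$ which contains a point of $\Lambda x$. Then $n>d_0\geq\dots\geq d_n\geq0$, so $d_j=d_{j+1}$ for some $j<n$. Call this number $d$ and put $\kappa=n-d$. Choose $Y_0\in Z_{j+1}$ of dimension $d$ through a point of $\Lambda x$, and let
\[
\mathcal Y=\{uY_0\mid u\in\Sigma\}.
\]
By the definition of $d_j$, each $V\in\mathcal Y$ is a maximal member of $Z_j$. For $w\in j\Sigma$, the ideal $I_{j+1}$ vanishes on $wV$, and hence $w^*I_j\subset\mathfrak m_V^\mu$.

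\emph{Second step: B\'ezout's inequality.}
Let $\cH$ be a sum of finitely many $H_u$, and let $D$ be an integer such that $D\cH-H_u$ is big for all $u\in2m_0\Sigma$. For $Y$ admissible put $\deg_\cH Y=\cH^{\dim Y}\cdot Y$, computed with strict transforms. This is a positive integer.

Let $\varphi$ be one of the given generators of $w^*I_j$, with $w\in j\Sigma$. It is a section of a sum of at most $t$ divisors $H_u$, $u\in2m_0\Sigma$. A multiple of each $D\cH-H_u$ is equivalent to an effective divisor defined over $\KK$, and such a divisor contains no admissible subvariety. So, if $\varphi$ does not vanish on an admissible $Y$, then
\begin{equation}\label{cut}
\sum_{Y'}\operatorname{ord}_{Y'}(\varphi)\deg_\cH Y'\leq Dt\deg_\cH Y,
\end{equation}
where $Y'$ runs over the admissible prime divisors of $Y$.

Denote by $e_V(Y)$ the multiplicity of $Y$ along $V$, which is zero if $V\not\subset Y$. We claim that every admissible $Y$ of dimension $d+i$, $i\geq0$, satisfies
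\[
\mu^i\sum_{V\in\mathcal Y}e_V(Y)\deg_\cH V\leq(Dt)^i\deg_\cH Y .
\]
This is clear for $i=0$. Suppose that $i>0$ and that $Y$ contains a member of $\mathcal Y$. Then $Y\notin Z_j$, so some $\varphi$ as above does not vanish on $Y$. As $\varphi\in\mathfrak m_V^\mu$, we have $\sum_{Y'}\operatorname{ord}_{Y'}(\varphi)e_V(Y')\geq\mu\,e_V(Y)$ for all $V\in\mathcal Y$. The claim follows from \eqref{cut} by induction. For $Y=X_\Omega$ it gives
\begin{equation}\label{count}
\#\mathcal Y\leq(Dc\log N)^\kappa\,\cH^n .
\end{equation}

\emph{Third step: two choices of $\cH$.}
With $\cH=H$, Siu's inequality and \eqref{sizes} allow $D\leq N^{a+o(1)}$. For the second choice, let $\Delta=H_{u_1}\cdots H_{u_n}$ be maximal among all choices of $u_i\in2m_0\Sigma$, and put $\cH=\sum_iH_{u_i}$. Then
\[
\Delta\leq\cH^n\leq n^n\Delta,\qquad H_u\cdot\cH^{n-1}\leq n^{n-1}\Delta\quad(u\in2m_0\Sigma).
\]
So Siu's inequality allows $D=n^n+1$. Using both choices in \eqref{count}, we obtain
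\[
\#\mathcal Y\leq N^{\min(v,\kappa a)+o(1)} .
\]

\emph{Fourth step: the stabilizer.}
Let $\Lambda'$ be the stabilizer of $Y_0$, and let $\rho$ be its corank. A coset of $\Lambda'$ projects injectively to some set of $r-\rho$ coordinates, so it contains at most $(2N+1)^{r-\rho}$ points of $\Sigma$. Since $\#\Sigma\gg N^{r-\ell}$, we get $\#\mathcal Y\gg N^{\rho-\ell}$. Hence $\rho\leq\ell+\min(v,\kappa a)+o(1)$. As $\rho$ is an integer and $\kappa\leq n$, the error term can be dropped for large $N$.

Finally $\Lambda'x$ lies in a translate of $Y_0$ by an element of $\Lambda$, which has codimension $\kappa$. Lemma \ref{artin} provides the first integrals.
\end{proof}

\subsection{An interpolation matrix}

\begin{lem}\label{space}
There is a product $\cM$ of $O(\log N)$ spaces $E_u$, $u\in n\Sigma$, such that
\[
\dim(\cM E_u^{n+2})\leq2\dim\cM\qquad\text{for all }u\in n\Sigma .
\]
\end{lem}
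\begin{proof}
Start with $\cM=\KK$. As long as some $u$ violates the inequality, replace $\cM$ by $\cM E_u^{n+2}$. After $i\geq1$ steps we have $\dim\cM\geq2^i$, and $\cM=E_{u_1}\cdots E_{u_t}$ with $t=(n+2)i$. The linear system $\cM$ maps $X$ birationally onto a non-degenerate variety of degree $(H_{u_1}+\dots+H_{u_t})^n$. The degree of such a variety exceeds its codimension, so $2^i\leq t^nN^{v+o(1)}+n$. Thus the process stops after $O(\log N)$ steps.
\end{proof}

Let $s_1,\dots,s_h$ be a basis of $\cM$. For each coordinate $z\in\{z_1,\dots,z_M\}$ consider the following matrix with entries in $R$:
\[
\mathbf M_z=\Big(s_k(wx)\,(w^*z)^j\Big)_{(k,j),\,w}.
\]
Its $(n+3)h$ rows are indexed by $1\leq k\leq h$ and $0\leq j\leq n+2$. Its columns are indexed by $w\in m_0\Sigma$. Here $s_k(wx)\in\Omega$ is a constant, and $w^*z\in L$ is a function.

\begin{prop}\label{fullrank}
Let $N$ be large. If some $\mathbf M_z$ has a non-zero minor of size $(n+3)h$, then the conclusion of Theorem \ref{mainthm} holds.
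\end{prop}
\begin{proof}
For $0\leq j\leq n$, let $I_j$ be generated by the minors of size $(n+3-j)h$ of $\mathbf M_z$. These have weight at most $(n+2)(n+3)h$. We check the conditions of Proposition \ref{zero} with $\mu=h$. The first one is our hypothesis.

If $I_{j+1}$ vanishes on $Y$, then a square submatrix of size $(n+3-j)h$ has a kernel of dimension at least $h$ modulo $\mathfrak m_Y$. So its determinant lies in $\mathfrak m_Y^h$. This is the second condition.

Let $u\in n\Sigma$. As $u$ and $w$ commute, the entries of $\mathbf M_z$ at the point $ux$ are
\[
s_k(wx)\,z(w(ux))^j=\big(s_k\cdot(u^*z)^j\big)(wx).
\]
So every row is the list of values, at the points $wx$, of an element of $\cM E_u^{n+2}$. By Lemma \ref{space} the rank at $ux$ is at most $2h$. Thus the minors of size $3h$ vanish at $ux$, which is the third condition.
\end{proof}

\subsection{The degenerate case}

\begin{prop}\label{degenerate}
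Let $N$ be large, and suppose that no $\mathbf M_z$ has a non-zero minor of size $(n+3)h$. Then either the conclusion of Theorem \ref{mainthm} holds, or the closure of $\Lambda(x,y)$ has dimension at most $n$.
\end{prop}
\begin{proof}
For each $i$, the rows of $\mathbf M_{z_i}$ evaluated at $y$ are linearly dependent over $\Omega$. So there are $s_{i0},\dots,s_{i,n+2}\in\cM\otimes\Omega$, not all zero, such that the function
\[
P_i(\xi,\xi')=\sum_{j=0}^{n+2}s_{ij}(\xi)\,z_i(\xi')^j
\]
vanishes at $w(x,y)$ for all $w\in m_0\Sigma$. We view $P_i$ as a function on $\Spec(R\otimes_\KK L)$. The group $\Lambda$ acts diagonally on this scheme, and the first projection $\pi$ to $\Spec R$ is equivariant.

Let $U_l\subset\ZZ^r$ be the set of elements of word length at most $l$. Let $Z_l$ be the closed subscheme defined by the $w^*P_i$, for $w\in U_l$ and $1\leq i\leq M$. Let $\Phi_l$ be the set of points of $Z_l$ over the generic point of $\Spec R$. On $\Phi_0$ each coordinate $z_i$ satisfies a non-trivial equation of degree at most $n+2$, so $\#\Phi_0\leq(n+2)^M$. Hence $\Phi_l=\Phi_{l+1}$ for some $l\leq(n+2)^M$. This set is $\Lambda$-invariant, since $u\Phi_{l+1}\subset\Phi_l$ for $u\in U_1$. Its closure in $X_\Omega\times X_\Omega$ has dimension at most $n$. By the choice of $m_0$, we have $u(x,y)\in Z_l$ for all $u\in n\Sigma$.

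We claim that $\pi:Z_l\to\Spec R$ is flat over $\{\varphi\neq0\}$, for some non-zero $\varphi\in R$ of weight $O(\log N)$. Let $\mathbb A$ be the affine space over $\KK$ with coordinates $c_{ijw}$, $w\in U_l$. Let $\mathcal Z\subset\mathbb A\times\Spec L$ be defined by the equations $\sum_jc_{ijw}(w^*z_i)^j=0$. Then $Z_l$ is the pull-back of $\mathcal Z$ by the map $\sigma:\Spec R\to\mathbb A$ with coordinates $w^*s_{ij}$.

By generic flatness and noetherian induction, $\mathbb A$ is a finite union of reduced locally closed subsets over which $\mathcal Z$ is flat. We can take each of them to be the part of a closed set where one polynomial $b$ does not vanish. These data depend only on $l$, so the degrees of the polynomials $b$ are bounded independently of $N$. The map $\sigma$ sends the generic point into one of these subsets. It then sends the whole open set $\{\sigma^*b\neq0\}$ into the same subset. The function $\varphi=\sigma^*b$ lies in $\prod_{w\in U_l}(w^*\cM)^{\deg b}\otimes\Omega$, which proves the claim.

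If $\varphi(ux)=0$ for all $u\in n\Sigma$, we apply Proposition \ref{zero} with $\mu=1$ and $I_0=\dots=I_n=(\varphi)$. Otherwise $Z_l$ is flat over $\Spec R$ at some point $u(x,y)$. By going-down, this point lies in the closure of $\Phi_l$. Since $\Phi_l$ is invariant, so does the whole orbit $\Lambda(x,y)$.
\end{proof}

\section{Translation groups in a centralizer}\label{translations}

\begin{prop}\label{sections}
Let $\Gamma\subset\Bir(X)$ have no first integral, and let $\Lambda\simeq\ZZ^r$ be a translation group which commutes with $\Gamma$. Then the elliptic elements of $\Lambda$ form a subgroup of corank at most $n^3$.
\end{prop}

Let $F=L^\Lambda$, of transcendence degree $b$. Let $G$ be the corresponding algebraic group over $\Fb$, of dimension $g=n-b$. Then $\Lambda$ is a Zariski dense subgroup of $G(\Fb)$, because it has no first integral on $G$.

The field $F$ is $\Gamma$-invariant. Let $\Gb$ be the group of automorphisms of $L\otimes_F\Fb$ which extend an element of $\Gamma$. It preserves $\Fb$ and contains $\Aut(\Fb/F)$. Since $F^\Gamma=\KK$, taking symmetric functions shows that
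\begin{equation}\label{finiteorbit}
\text{an element of $\Fb$ with finite $\Gb$-orbit belongs to $\KK$.}
\end{equation}
Each $\gamma\in\Gb$ defines a semilinear birational self-map of $G$ which commutes with a dense group of translations. It is therefore regular, and $\xi\mapsto\gamma(\xi)-\gamma(0)$ is additive. In this way $\Gb$ acts on $G$ by semilinear group automorphisms which fix every point of $\Lambda$.

\begin{lem}\label{coset}
Let $Q$ be a semi-abelian variety over $\KK$, and let $q\in Q(\Fb)$. Suppose that every $\Gb$-conjugate of $q$ has the form $\alpha(q)$, with $\alpha$ an automorphism of the algebraic group $Q$. Then the smallest closed subset $Z\subset Q$ defined over $\KK$ and containing $q$ is a coset of a semi-abelian subvariety of dimension at most $b$.
\end{lem}
\begin{proof}
We have $\dim Z\leq b$, and the automorphisms $\alpha$ preserve $Z$. Dividing $Q$ by the reduced identity component of the stabilizer of $Z$, we may assume that this stabilizer is finite. We must show that $Z$ is a point.

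Let $Q_Z$ be the semi-abelian subvariety generated by $Z-Z$. By a theorem of Pink and Roessler, an automorphism of $Q$ which preserves a subvariety $Z$ with finite stabilizer has finite order on $Q_Z$. (This is \cite[Theorem 3.1]{PR04} for an isogeny of degree one, in which case only weight zero occurs.) A torsion subgroup of $\Aut(Q_Z)$ is finite, because $\Aut(Q_Z)$ embeds in some $\operatorname{GL}_m(\ZZ)$. An automorphism which preserves $Z$ and is trivial on $Q_Z$ acts on $Z$ by a translation, hence through the finite stabilizer. So $q$ has finitely many conjugates, and $q\in Q(\KK)$ by \eqref{finiteorbit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sections}]
Suppose that a subgroup of corank at most $4bg$ of $\Lambda$ is not dense in $G$. Then we replace $G$ by the identity component of its closure, which is $\Gb$-invariant, and $\Lambda$ by the part of the subgroup lying in this component. After at most $g$ replacements, \emph{every subgroup of corank at most $4bg$ of $\Lambda$ is dense in $G$}. We will find one such subgroup consisting of elliptic elements. This is enough, since $4bg(g+1)\leq n^3$.

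Let $U$ be the largest connected unipotent subgroup of $G$. Then $G/U$ is an extension of an abelian variety $J$ by a torus $T$, and $\Gb$ acts on all these groups.

\emph{The abelian part.}
All $\Gb$-conjugates of $J$ are isomorphic to $J$. An abelian variety has only finitely many polarizations of a given degree up to automorphism (\cite{NN81}, \cite[Theorem 18.1]{Mil86}). So the point defined by $J$ in a coarse moduli space of polarized abelian varieties has finite orbit. By \eqref{finiteorbit}, $J=J_0\otimes\Fb$ with $J_0$ defined over $\KK$.

The action of $\gamma\in\Gb$ on $J$ differs from its action through $\Fb$ by an automorphism of $J_0$. So Lemma \ref{coset} applies to the point of a power of $J_0$ given by a basis of $\Lambda$. It yields an abelian variety $Q'$ of dimension at most $b$, and a homomorphism $\Lambda\to\Hom(Q',J_0)$ whose kernel has its image in $J_0(\KK)$. This kernel has corank at most $4b\dim J$, and we replace $\Lambda$ by it. It is still dense in $J$, so $\Gb$ acts on $J$ through $\Fb$ only.

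\emph{The toric part.}
We use Cartier duality for $1$-motives \cite[\S10.2]{Del74}. The dual of $[\Lambda\to J_0]$ is a semi-abelian variety $G^\vee$ over $\KK$, an extension of $J_0^\vee$ by $\Hom(\Lambda,\Gm)$. The dual of $[\Lambda\to G/U]$ is a homomorphism $q:\Theta\to G^\vee(\Fb)$, where $\Theta$ is the character lattice of $T$. By functoriality, each $\Gb$-conjugate of $q$ is the composition of $q$ with an automorphism of $\Theta$. So Lemma \ref{coset} applies to $q$ in $Q=\Hom(\Theta,G^\vee)$. Let $Q''\subset Q$ be the semi-abelian subvariety it provides.

The maximal torus $T''$ of $Q''$ lies in $\Hom(\Theta\otimes\Lambda,\Gm)$. This defines a homomorphism $\Lambda\to\Hom(\Theta,\Hom(T'',\Gm))$, whose kernel has corank at most $b\dim T$. Replace $\Lambda$ by this kernel. The two replacements have cost at most $4bg$ in corank, so $\Lambda$ is still dense in $G$. The new $Q''$ is a quotient of the old $Q''/T''$, hence an abelian variety.

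If $Q''\neq0$, then $G^\vee$ contains a non-zero abelian variety. By duality, some non-zero homomorphism from $J_0$ to an abelian variety kills the image of $\Lambda$. This contradicts density. So $Q''=0$ and $q$ is defined over $\KK$. Dualizing again, $G/U=G_0\otimes\Fb$ for a semi-abelian variety $G_0$ over $\KK$, and $\Lambda$ maps into $G_0(\KK)$.

\emph{The unipotent part.}
Let $u\in\Lambda$. We claim that a non-zero multiple of $u$ lies in $\psi(G_1(\KK))$, for some connected algebraic group $G_1$ over $\KK$ and some homomorphism $\psi:G_1\otimes\Fb\to G$. In characteristic $p$, multiplication by a large power of $p$ on $G$ factors through $G/U$, and we take $G_1=G_0$. In characteristic zero, the universal vector extension $G_0^\natural$ of $G_0$ maps to $G$ over $G/U$. Then $u$ differs from the image of a $\KK$-point by a vector of $U$, and we take $G_1=G_0^\natural\times\mathbb G_a$.

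These data are defined over a finite extension $F'$ of $F$. So $G_1$ acts rationally on a $\KK$-variety $X'$ with function field $L\otimes_FF'$, and the iterates of $u$ have bounded degree on $X'$. The map $X'\dashrightarrow X$ is equivariant and generically finite, so $u$ is elliptic on $X$.
\end{proof}

\section{Proofs of the main results}\label{proofsection}

\begin{proof}[Proof of Theorem \ref{growththm}]
The bounds on $\ell$ and $a$ are Propositions \ref{lyapunov} and \ref{polynomial}. For $v$, write $H_{u_1}\cdots H_{u_n}=H\cdot H_{u_2-u_1}\cdots H_{u_n-u_1}$ and use $H_u\leq n\deg(u)H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
If $\Lambda$ has a first integral, take $\Lambda'=\Lambda$. Otherwise, since $\Lambda$ is unbounded, Lemma \ref{bounded} shows that the closure of $\Lambda(x,y)$ has dimension greater than $n$. We conclude by Propositions \ref{fullrank} and \ref{degenerate}.
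\end{proof}

\begin{proof}[Proof of Theorem \ref{abelianthm}]
We use induction on $n$, over all algebraically closed fields at once. In dimension zero there is nothing to prove. Let $\Lambda$ be the given group. We may pass to subgroups of finite index, so we assume that $\Lambda\simeq\ZZ^r$.

Suppose first that $\Lambda$ is bounded and has no first integral. By Weil's regularization theorem (\cite{Wei55}, see also \cite{RUvS24}), $\Lambda$ is dense in a commutative algebraic group $G$ acting regularly on a model of $X$. We may assume that $G$ is connected. By Rosenlicht's theorem, $G$ has a dense orbit. This orbit is a quotient group of $G$, so $\Lambda$ is a translation group.

In all other cases there are $\kappa\geq1$ and a subgroup $\Lambda'$ with $\kappa$ algebraically independent first integrals, whose corank is at most
\[
n-1+120n^2\kappa\leq121n^2\kappa .
\]
Indeed, either $\Lambda$ itself has a first integral, or Theorems \ref{mainthm} and \ref{growththm} apply. After passing to a subgroup of finite index, $F=L^{\Lambda'}$ is algebraically closed in $L$. A field is separable over the fixed field of any group of automorphisms. So $L\otimes_F\Fb$ is the function field of a variety $X'$ over $\Fb$, of dimension at most $n-\kappa$.

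By induction, $\Lambda'$ has a subgroup $\Lambda''$ of corank at most $121(n-\kappa)^3$ which is a translation group on $X'$. Since $(L\otimes_F\Fb)^{\Lambda''}=L^{\Lambda''}\otimes_F\Fb$, it is also a translation group on $X$. Its corank in $\Lambda$ is at most $121n^2\kappa+121(n-\kappa)^3\leq121n^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{centthm}]
It suffices to treat free abelian subgroups of finite rank. Apply Theorem \ref{abelianthm}, and then Proposition \ref{sections}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{geomcor}]
By Theorem \ref{abelianthm}, $\Lambda$ contains an infinite translation group. Its elements act trivially on the base of a fibration and are elliptic on the generic fiber. So their dynamical degrees equal $1$, by the product formula for relative dynamical degrees \cite{Dan20}. The geometric generic fiber is birational to a non-zero connected algebraic group. If this group is not an abelian variety, then it is ruled by Chevalley's structure theorem, and $X$ is uniruled.
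\end{proof}

\begin{exa}[The plane]\label{plane}
Let $\Lambda\simeq\ZZ^2$ lie in the Jonqui\`eres group $\operatorname{PGL}_2(\KK)\ltimes\operatorname{PGL}_2(\KK(x))$ and act faithfully on the base. The degree in $x$ of a representing matrix is subadditive under composition, so $\deg(u)=O(|u|)$. Hence $\ell=0$ and $v\leq1$.

Suppose that $\Lambda$ is unbounded. By Theorem \ref{mainthm}, some $u\neq0$ has a first integral. The field $L^u$ is $\Lambda$-invariant, and is the function field of a smooth projective curve $C$. It meets $\KK(x)$ only in $\KK$, since $u$ has infinite order on the base. Then $\Lambda$ acts by automorphisms on the normalization of $\PP^1\times C$ in $L$ and preserves an ample numerical class, a contradiction. So $\Lambda$ is bounded, which is \cite[Corollary 1.4]{Zha19}.
\end{exa}

In the last two examples, $\KK$ has characteristic zero.

\begin{exa}[Centralizers of quadratic rank]\label{quadratic}
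Let $\alpha\in(\KK^*)^m$ have multiplicatively independent coordinates. Let $\mathcal R$ be a commutative unital ring of integer $m\times m$ matrices, of rank $\lfloor m^2/4\rfloor+1$; for instance, take the span of the identity and of an upper right block. For $A\in\mathcal R$ define an automorphism of $\Gm^m\times\Gm^m$ by
\[
f_A(x,y)=(\alpha^Ax,\ x^Ay).
\]
These maps commute, because $f_Af_B(x,y)=(\alpha^{A+B}x,\ \alpha^{AB}x^{A+B}y)$. The group they generate maps onto $(\mathcal R,+)$, and only the elements of the kernel are elliptic.

A Laurent polynomial which $f_{\mathrm{Id}}^*$ multiplies by a unit is a monomial, and no non-constant monomial is invariant. So $f_{\mathrm{Id}}$ has no first integral. Thus the bound in Theorem \ref{centthm} cannot be less than $\lfloor m^2/4\rfloor+1$ for $\operatorname{Cr}_{2m}(\KK)$.
\end{exa}

\begin{exa}[Equality in Theorem \ref{mainthm}]\label{sharp}
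In each of the following unbounded groups, no non-trivial element has a first integral, and $r=\ell+v$.
\begin{enumerate}
\item The totally positive units of a totally real number field of degree $n\geq2$, acting on $\Gm^n$ by monomial maps. Here $(\ell,v)=(n-1,0)$. This also shows that the bound in Theorem \ref{abelianthm} cannot be less than $n-1$.
\item The cyclic group generated by $(x,y)\mapsto(\alpha x,xy)$, where $\alpha\in\KK^*$ has infinite order. Here $(\ell,v)=(0,1)$.
\item The group generated by the two maps $(x,y)\mapsto(x+cP,\,y+cx)$, $c\in\{1,i\}$, on $E\times E$. Here $E$ is an elliptic curve with complex multiplication by $\ZZ[i]$, the point $P$ has infinite order, and $(\ell,v)=(0,2)$.
\end{enumerate}
\end{exa}

\end{document}
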